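\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title{Division algebras over $\overline{\F}_2(x,y)$ are cyclic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraic closure of the field with two elements. We show that every central division algebra over $k(x,y)$ is cyclic, whatever its degree and ramification.
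\end{abstract}

\maketitle

\section{Main result}

Let $k$ be an algebraically closed field and $L=k(x,y)$. It is an old question whether every finite-dimensional central division algebra over $L$ is cyclic; see \cite{KRTY}, and \cite{ABGV} for background. Index equals exponent over $L$ by de Jong \cite{dJ} and Lieblich \cite{Li}, but cyclicity has required restrictions on the ramification or on the degree. Kunyavski\u\i, Rowen, Tikhonov and Yanchevski\u\i\ \cite{KRTY} proved it in characteristic $0$ for algebras ramified along a quartic, extending work of Ford, Jacob and Van den Bergh. Degrees $2$ and $3$ are classical, degrees $4$ and $8$ are treated in characteristic $\ne2$ in \cite{RST,Ro}, and degree $5$ was recently settled over all fields by Belmans and Van den Bergh \cite{BV}. For a general prime exponent $p$, Matzri \cite{Ma} showed that $p-1$ symbols suffice.

We answer the question completely for $k=\overline{\F}_2$. To our knowledge, this is the first algebraically closed field for which the answer is known. Our argument does not decide the question for other fields $k$, such as $\mathbb C$.

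As in \cite{KRTY}, we work on the projective line over $k(x)$ and use Faddeev's theory. The new point is that in characteristic $2$ the ramification points, however numerous, lie in a finite group of translations of this line. Fourier analysis on that group reduces the problem to splitting torsors under abelian varieties of $\mathrm{GL}_2$-type, and this can be done with Heegner points.

\bigskip

From now on $k=\overline{\F}_2$ and $l=k(x)$. Unless otherwise stated, $n>1$ is a power of an odd prime $p$. Fix a primitive $n$th root of unity in $k$. Brauer groups are written additively, and $(a,b)$ is the class of the symbol algebra of degree $n$. Its residue at a discrete valuation $v$ is the class of $a^{v(b)}/b^{v(a)}$ modulo $n$th powers. Let $l'/l$ be a finite extension. By the theorems of Faddeev and Tsen \cite[Ch.~6]{GS}, a class in ${}_n\Br(l'(y))$ is determined by its residues at the finite closed points of $\PP^1_{l'}$, and the product of the norms of all its residues is an $n$th power.

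For $\lambda\ne0,1$ in a field containing $k$, define a smooth projective curve $C_\lambda$ and a function $\omega$ on it by
\[
C_\lambda\colon\ z^n=\frac{t(t+1)}{t+\lambda},\qquad \omega=\frac{\lambda(t+1)}{t(t+\lambda)}.
\]
This curve arises as follows. If $s$ is transcendental and $w^2+w=\lambda(s^2+s)$, then $t=(w+1)/(s+1)$ satisfies
\begin{equation}\label{eq:conic}
s=\frac{t(t+1)}{t^2+\lambda},\qquad \frac{s}{s+1}=\frac{t(t+1)}{t+\lambda},\qquad \frac{w}{w+1}=\omega .
\end{equation}

\begin{theorem}\label{th:main}
Every central division algebra $\cD$ over $L=\overline{\F}_2(x,y)$ is cyclic, and $\ind(\cD)=\exp(\cD)$.
\end{theorem}

The proof has two parts. The first is an elementary normal form for Brauer classes.

\begin{prop}\label{prop:form}
Let $0\ne\alpha\in{}_n\Br(L)$. For a suitable choice of the generators $x,y$ of $L$, there are a nonconstant $\phi\in l[y]$, finitely many finite separable extensions $l_i=l(c_i)$ with the $c_i$ nonzero and pairwise nonconjugate over $l$, polynomials $w_i\in l_i[y]$, and elements $\eta_i\in l_i^*$ such that:
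\begin{enumerate}
\item[(i)] $w_i^2+w_i=c_i\phi$;
\item[(ii)] $\alpha=\sum_i\cor_{l_i(y)/L}\bigl(\eta_i,\,w_i/(w_i+1)\bigr)$;
\item[(iii)] $\ord_P\eta_i\in\ord_P(c_ih^p)\,\Z+n\Z$ for every place $P$ of $l_i$ and every $h\in l^*$.
\end{enumerate}
\end{prop}

The second part splits all the terms of (ii) at once.

\begin{prop}\label{prop:split}
Let $l_i,c_i,\eta_i$ be as in Proposition \ref{prop:form}. There is $f\in l^*$ such that, for every $i$, the function $\lambda_i=c_if$ is nonconstant and $(\eta_i,\omega)=0$ in $\Br(l_i(C_{\lambda_i}))$.
\end{prop}

\begin{remark}
The proof of Proposition \ref{prop:split} combines Katz's method of moments \cite{K3} with Qiu's Gross--Zagier formula over function fields \cite{Qi}. The idea of forcing rank by self-duality appears in \cite{MR,Ul}, and that of splitting torsors with Heegner points in \cite{CW}. In the proof below, the passage from a dihedral splitting field to a symbol is the theorem of Rowen and Saltman \cite{RS}, obtained by the computation of Rosset and Tate \cite{RT}.
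\end{remark}

\begin{proof}[Proof of Theorem \ref{th:main} from Propositions \ref{prop:form} and \ref{prop:split}]
A tensor product of cyclic algebras of coprime degrees is cyclic. So we may assume that the order $n$ of $\alpha=[\cD]$ is a prime power. It suffices to represent $\alpha$ by a cyclic algebra of degree $n$, since such an algebra must be a division algebra.

Suppose that $n$ is odd. Take the data given by the two propositions, and adjoin to $L$ elements $s,z$ with
\[
s^2+s=\phi/f,\qquad z^n=a:=s/(s+1).
\]
Then $w_i^2+w_i=\lambda_i(s^2+s)$. By \eqref{eq:conic}, every compositum of $l_i(y)$ and $L(s,z)$ contains a copy of $l_i(C_{\lambda_i})$ in which $w_i/(w_i+1)=\omega$. By the double coset formula, $L(s,z)$ splits each term of (ii), and hence splits $\alpha$. Thus $\alpha_{L(s)}=(a,b)$ for some $b\in L(s)^*$.

If $s\in L$ we are done. Otherwise $N_{L(s)/L}(a)=1$, and $b=b_0+b_1a$ with $b_0,b_1\in L$. If $b_0b_1=0$, the projection formula gives $2\alpha=\cor(a,b)=0$, which is impossible. So $b=b_0(1-ca)$ with $c\in L^*$. The Steinberg relation gives $(a,b)=(a,b_0)-(c,1-ca)$, whence
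\[
2\alpha=\cor(a,b)=-\bigl(c,\,N_{L(s)/L}(1-ca)\bigr).
\]
As $n$ is odd, $\alpha$ is a symbol.

The case $n=2^r$ needs only classical tools. By Albert's criterion \cite[Ch.~VII]{Al}, it is enough to show that every class $\alpha$ killed by $2^r$ is split by a simple purely inseparable extension of degree at most $2^r$. We use induction on $r$, the case $r=0$ being trivial. Let $L'=L(e)$ be such an extension for $2\alpha$. Over $L'$, classes of order $2$ are sums of quaternion classes. Since $L'$ is a $C_2$-field, its six-dimensional Albert forms are isotropic, so $\alpha_{L'}$ is a single quaternion class $[a,b)$.

If $L'=L$, then $L(\sqrt b)$ splits $\alpha$. Otherwise $L''=L(e^2)$ is the unique maximal proper subextension of $L'/L$, and it contains all squares of $L'$. If $b\in L''$, choose $\mu\in L'$ with $\mu+a\notin L''$ and multiply $b$ by the norm $\mu^2+\mu+a$. This does not change $[a,b)$. So we may assume $b\notin L''$. Then $L'=L(b)$, and $L(\sqrt b)$ is the required extension.
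\end{proof}

\section{Proof of Proposition \ref{prop:form}}

\subsection{Choice of coordinates}
Fix a plane model $\PP^2_k$ of $L$. A \emph{marked branch} is a place of an irreducible curve $C\subset\PP^2_k$ at which the residue of $\alpha$ along $C$ has order not divisible by $n$. There are finitely many of them. The next lemma is a variant of Max Noether's reduction of singularities.

\begin{lemma}\label{lem:cremona}
After a Cremona transformation, all marked branches are smooth.
\end{lemma}

\begin{proof}
Suppose that a singular marked branch is centered at $O$. Apply the quadratic transformation based at $O$ and two general points. The sides of the base triangle are not components of the ramification curve. They contain no center of a marked branch except $O$, and they are not tangent to the marked branches at $O$. So the marked branches at $O$ are replaced by their strict transforms under the blowup of $O$, and the others are unchanged. Any new marked branch lies on a line and is smooth. Thus the sum of the $\delta$-invariants of the marked branches decreases.
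\end{proof}

Choose a point $O$ that lies neither on the ramification curve nor on the tangent line of any marked branch. Require also that, for each component of the ramification curve, $O$ is off the tangent line at some smooth point. Choose affine coordinates so that $x$ is the projection from $O$. The point $y=\infty$ of $\PP^1_l$ is the exceptional curve over $O$, and $\alpha$ is unramified there by purity. The components of the ramification curve are separable over $l$, and the marked branches are unramified over $l$.

Let $\Theta\subset l^{\mathrm{sep}}$ be the set of geometric points of $\PP^1_l$ at which $\alpha$ ramifies. Represent the residues by elements $\eta_\theta\in l(\theta)^*$, chosen Galois equivariantly, and put $\eta_\theta=1$ for $\theta\notin\Theta$. Then $\prod_\theta\eta_\theta\in l^{*n}$.

Let $\Sigma_0$ be the set of places of $l$ below the marked branches. Units of complete discretely valued fields with residue field $k$ are $n$th powers. So, for every place $P$ of $l(\theta)$ above a place $b$ of $l$,
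\begin{equation}\label{eq:local}
\eta_\theta\in l_b^*\cdot l(\theta)_P^{*n},\qquad\text{and}\qquad \eta_\theta\in l(\theta)_P^{*n}\ \text{ if } b\notin\Sigma_0 .
\end{equation}

\subsection{Additive polynomials}
For a finite subgroup $V\subset l^{\mathrm{sep}}$, the polynomial $\phi_V(y)=\prod_{v\in V}(y+v)$ is additive. Suppose that $V$ is Galois stable, so that $\phi_V\in l[y]$. For $0\ne\psi\in\Hom(V,\F_2)$, choose $v_1$ with $\psi(v_1)=1$ and put
\[
w_\psi=\phi_{\ker\psi}(y)/\phi_{\ker\psi}(v_1),\qquad c_\psi=\phi_{\ker\psi}(v_1)^{-2}.
\]
Put also $w_0=c_0=0$. Then
\begin{equation}\label{eq:AS}
w_\psi|_V=\psi,\qquad w_\psi^2+w_\psi=c_\psi\phi_V .
\end{equation}
Since $w_\psi(0)=0$, the element $c_\psi$ determines $w_\psi$, and hence $\psi$. Therefore $l(c_\psi)$ is the fixed field of the stabilizer of $\psi$, and $w_\psi\in l(c_\psi)[y]$.

\begin{lemma}\label{lem:good}
There is a finite Galois stable subgroup $V\supset\Theta$ such that $\nu(c_\psi)\notin p\Z_{(p)}$ for every $\psi\ne0$ and every extension $\nu\colon\bar l^{\,*}\to\Q$ of a valuation $\ord_b$ with $b\in\Sigma_0$.
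\end{lemma}

\begin{proof}
Start with the group $V$ generated by $\Theta$. For $a\in l^*$, the roots of $\phi_V^2+a\phi_V$ form a Galois stable group $V'$ containing $V$ with index $2$. If $aX^2+X=c_\psi$, then $w'=X\phi_V+w_\psi$ satisfies $w'^2+w'=X^2\phi_{V'}$. So $\psi'=w'|_{V'}$ is an element of $\Hom(V',\F_2)$. As $\deg w'<|V'|$, we have $w'=w_{\psi'}$ and $c_{\psi'}=X^2$. By counting, every $c_{\psi'}$ arises in this way.

Fix $b\in\Sigma_0$ and an extension $\nu$. The set $R=\{-\nu(c_\psi):\psi\ne0\}$ does not depend on the extension. Put $m=\ord_b a$. By the Newton polygon, passing to $V'$ replaces $R$ by
\[
\{2m\}\cup\{\min(2\rho,\rho+m):\rho\in R\}.
\]
Call a rational number \emph{bad} if it lies in $p\Z_{(p)}$. We use two kinds of steps, both with $m$ prime to $p$.

A step with $m>\max R+1$ doubles $R$ and adds an element that is not bad, at distance greater than $2$ from the rest. After several such steps, all gaps in $R$ exceed $2$.

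Next let $\rho$ be the least bad element. Choose $m<\rho$ larger than the predecessor of $\rho$, if there is one. The elements below $\rho$ are doubled, and neither $2m$ nor $\rho+m$ is bad. The elements above $\rho$ are translated by $m$, and each keeps its distance from its predecessor. So this step can be repeated, and after finitely many repetitions no bad element is left.

Further steps of the first kind create no bad elements. Hence we may use the same number of steps for all $b\in\Sigma_0$. Weak approximation provides elements $a$ with the required orders.
\end{proof}

\subsection{Fourier expansion}
Take $V$ as in Lemma \ref{lem:good}, and put
\[
\phi=\phi_V,\qquad \eta_\psi=\prod_{v\in V}\eta_v^{(-1)^{\psi(v)}}\in l(c_\psi)^*.
\]
Let the $\psi_i$ represent the Galois orbits of nonzero elements of $\Hom(V,\F_2)$. Put $c_i=c_{\psi_i}$ and $w_i=w_{\psi_i}$. Then (i) is \eqref{eq:AS}.

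The function $w_\psi/(w_\psi+1)$ has order $(-1)^{\psi(v)}$ at $v\in V$ and has no other zeros or poles. Residues commute with corestriction. So the class $\sum_i\cor(\eta_{\psi_i},w_i/(w_i+1))$ is unramified outside $V$, and its residue at $v\in V$ is
\[
\prod_{\psi\ne0}\eta_\psi^{(-1)^{\psi(v)}}=\eta_v^{|V|}\prod_{v'\in V}\eta_{v'}^{-1}.
\]
The last product is an $n$th power in $l$, so this class equals $|V|\alpha$. Choose $u$ with $u|V|\equiv1\pmod n$. Then (ii) holds with $\eta_i=\eta_{\psi_i}^u$.

Finally, let $P$ be a place of $l_i$ above $b$, with ramification index $e$. The element $\eta_i$ is a product of powers of norms $N_{l_i(\theta)/l_i}(\eta_\theta)$. If $b\notin\Sigma_0$, then $n\mid\ord_P\eta_i$ by \eqref{eq:local}. If $b\in\Sigma_0$, then $\ord_P\eta_i\in e\Z+n\Z$ by \eqref{eq:local}, while $\ord_P(c_ih^p)/e\notin p\Z_{(p)}$ by Lemma \ref{lem:good}. The latter says that $e\in\ord_P(c_ih^p)\Z_{(p)}$. This proves (iii). \qed

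\section{Proof of Proposition \ref{prop:split}}

We shall use the following consequence of Qiu's formula, which holds in every characteristic.

\begin{theorem}[Qiu]\label{th:qiu}
Let $A$ be an abelian variety over a global function field $F$ such that $M=\End_F(A)\otimes\Q$ is a totally real field of degree $\dim A$. Suppose that $A$ has purely toric reduction at a place $\infty$. Let $E/F$ be a separable quadratic extension in which $\infty$ is inert. If the factor of $L(s,A_E)$ attached to each embedding $M\to\mathbb C$ has a simple zero at $s=1$, then $A(E)$ is infinite.
\end{theorem}

This is \cite[Theorem 1.2.1]{Qi} for the trivial character of $E$. Indeed, the automorphic representation of $A$ has trivial central character and is an unramified twist of the Steinberg representation at $\infty$. The set of places with local sign $-1$ for $E/F$ contains $\infty$ and has odd cardinality. The variety $A$ is modular for the incoherent quaternion algebra ramified at this set \cite[\S1.2.4]{Qi}, and the local periods are nonzero by the theorem of Tunnell and Saito \cite[\S1.3.1]{Qi}. The formula then gives a CM point of nonzero height.

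\subsection{The Jacobian of $C_\lambda$}
The curves $C_\lambda$ form a smooth family of genus $n-1$ over $\PP^1\setminus\{0,1,\infty\}$. Let $J$ be its Jacobian. Let $\sigma$ generate the action of $\mu_n$ on $z$, and let $\iota$ be the involution
\[
(t,z)\mapsto\bigl((t+\lambda)/(t+1),\,1/z\bigr).
\]
It inverts $\sigma$ and fixes $\omega$. The curve is totally ramified over $t=0,1,\lambda,\infty$. So it has rational points, and $\frac1n\operatorname{div}\omega$ defines an $\iota$-invariant section $\xi$ of $J[n]$. Put
\[
\cT=(T_pJ)^\iota,\qquad \cV=\cT\otimes\Q_p .
\]
Since $p$ is odd, $\cV/\cT$ is a direct summand of $J[p^\infty]$. It contains $\xi$.

For $d\mid n$ with $d>1$, let $A_d\subset J$ be the image under $1+\iota$ of the abelian subvariety on which $\sigma$ satisfies the $d$th cyclotomic equation. The field $M_d=\Q(\zeta_d+\zeta_d^{-1})$ acts on $A_d$, up to isogeny, through $\sigma+\sigma^{-1}$, and $\dim A_d=[M_d:\Q]$. Moreover $K_d=M_d\otimes\Q_p$ is a field. We have $\cV=\bigoplus_d\cV_d$, where $\cV_d=V_pA_d$ has rank two over $K_d$. The Weil pairing gives an alternating form $\cV_d\times\cV_d\to K_d(1)$.

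Fix an isomorphism $\overline{\Q}_p\cong\mathbb C$. The embeddings of $K_d$ in $\overline{\Q}_p$ correspond to the pairs $\{\chi,\bar\chi\}$ of characters of $\mu_n$ of order $d$. The corresponding component $\cV_\chi$ of $\cV_d$ is isomorphic to the $\chi$-eigenspace of $V_pJ\otimes\overline{\Q}_p$. Up to a Tate twist, this is a hypergeometric sheaf, the middle convolution of the Kummer sheaves $\chi(t(t+1))$ and $\bar\chi(t)$. By \cite[Chs.~2, 3]{K2}, it is geometrically irreducible and tame. Inertia acts by a nontrivial unipotent representation at $0$ and at $1$, and by $\chi\oplus\bar\chi$ at $\infty$.

If $\F_Q\supset\mu_n$, view $\chi$ as a character of $\F_Q^*$, with $\chi(0)=0$, and put
\[
\tau_\chi(\lambda)=-Q^{-1/2}\sum_{t\in\F_Q}\chi(t(t+1))\,\bar\chi(t+\lambda)\qquad(\lambda\in\F_Q).
\]
For $\lambda\ne0,1$ this is the trace of Frobenius on $\cV_\chi$, normalized to weight $0$. The function $\tau_\chi$ is real, is bounded by $2$, and has sum $0$. For $c,c'\in\F_Q^*$, Deligne's theorem \cite{De} gives
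\begin{equation}\label{eq:orth}
Q^{-1}\sum_{a\in\F_Q}\tau_\chi(ca)\,\tau_{\chi'}(c'a)=\delta+O(Q^{-1/2}),
\end{equation}
uniformly in $c,c'$. Here $\delta=1$ if $c=c'$ and $\chi'\in\{\chi,\bar\chi\}$, and $\delta=0$ otherwise. Indeed, the singular points determine $c$, and inertia at $\infty$ determines $\{\chi,\bar\chi\}$.

\subsection{A family of functions $f$}
Let $B_i\to\PP^1_k$ be the smooth projective curve with function field $l_i$. Choose a finite nonempty set $\Sigma\subset\PP^1(k)$ such that, over each $b\notin\Sigma$:
\begin{itemize}
\item the maps $B_i\to\PP^1$ are \'etale, and the $c_i$ and $\eta_i$ are units;
\item the values $c_i(P)$, for all $i$ and all $P\in B_i$ above $b$, are pairwise distinct.
\end{itemize}
This is possible because the $c_i$ generate the $l_i$ and are pairwise nonconjugate. Choose distinct points $b_*$ and $b_i$ outside $\Sigma$, and points $P_i\in B_i$ above $b_i$. Let $\Sigma'$ consist of $\Sigma$, $b_*$ and the $b_i$.

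For a large integer $m$, put $\Delta=b_*+pm\sum_{b\in\Sigma}b$. Consider the affine space
\[
\mathbb A=\{f\in H^0(\PP^1,\mathcal O(\Delta)):\ \ord_{P_i}(c_if+1)\ge2\text{ for all }i\}.
\]
Its defining conditions prescribe the $1$-jets of $f$ at the $b_i$. Since $m$ is large, the $1$-jets of $f\in\mathbb A$ at any eight points outside $\Sigma'$ can be chosen freely, and so can the next Taylor coefficient at each $b_i$.

In particular, for $f$ to give a multiple zero of $\lambda_i=c_if$ or of $\lambda_i+1$ at a given point not above $\Sigma'$ is a condition of codimension two. So there is a dense open $S\subset\mathbb A$ on which the following hold:
\begin{itemize}
\item $f$ has polar divisor $\Delta$;
\item the poles of $\lambda_i$ are all the points above $\Sigma\cup\{b_*\}$, and those above $b_*$ are simple;
\item all zeros of $\lambda_i$ and $\lambda_i+1$ are simple, except for a double zero of $\lambda_i+1$ at $P_i$.
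\end{itemize}
Choose a finite field $\F_q\supset\mu_n$ over which all these data are defined.

Let $U_i\subset B_i\times S$ be the open set where $\lambda_i\ne0,1,\infty$, and let $U_{i,f}$ be its fiber over $f$. We pull back $J$, $\cT$, $\cV$ and $\xi$ by $\lambda_i$ without changing notation. The boundary of $U_i$ is finite \'etale over $S$, and the sheaves are tame along it. Hence their relative cohomology sheaves on $S$, with or without compact supports, are lisse and commute with base change. Let $\cH_{i,d}$ be the lisse sheaf with stalks
\[
\operatorname{im}\bigl(H^1_c(U_{i,f},\cV_d)\to H^1(U_{i,f},\cV_d)\bigr)=H^1(B_i,j_*\cV_d),
\]
where $j\colon U_{i,f}\to B_i$ is the inclusion. It is pure of weight $0$ by \cite{De}. The cup product gives it a nondegenerate symmetric $K_d$-bilinear form.

At a simple pole of $\lambda_i$, inertia has no nonzero invariants on $\cV_d$. So $H^0$ and $H^2$ of $j_*\cV_d$ vanish. The codimension of the inertia invariants is $0$ or $2$ at each pole, and is $1$ at each of the $2\deg\lambda_i-1$ points where $\lambda_i\in\{0,1\}$. The Euler characteristic formula gives
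\[
\operatorname{rank}_{K_d}\cH_{i,d}=4g(B_i)-4+(2\deg\lambda_i-1)+2e_{i,d}
\]
with an integer $e_{i,d}\ge0$. Thus \emph{the rank is odd}, and it is at least $5$ for large $m$. Fix a base point $f_0\in S(k)$, and let $H_{i,d}$ be the stalk there.

\begin{lemma}\label{lem:open}
The image of $\pi_1(S_k)$ in $\prod_{i,d}\mathrm O(H_{i,d})$ contains an open subgroup of $\prod_{i,d}\mathrm{SO}(H_{i,d})$.
\end{lemma}

\begin{proof}
Over $\overline{\Q}_p$ our sheaves split into components $\cH_\kappa$, indexed by $\kappa=(i,\{\chi,\bar\chi\})$. Let $Q$ be a power of $q$. For $f\in\mathbb A(\F_Q)$, put
\[
X_\kappa=Q^{-1/2}\sum_bX_{\kappa,b},\qquad X_{\kappa,b}=-\sum_{P\in B_i(\F_Q),\ P\mapsto b}\tau_\chi\bigl(c_i(P)f(b)\bigr),
\]
where $b$ runs over $\PP^1(\F_Q)\setminus\Sigma'$. For $f\in S(\F_Q)$, the trace formula shows that the trace of Frobenius on $\cH_\kappa$ is $X_\kappa+O(Q^{-1/2})$.

Let $f$ be uniformly distributed on $\mathbb A(\F_Q)$. Any eight of the values $f(b)$ are independent and uniform. The $X_{\kappa,b}$ are bounded, with mean $0$. By \eqref{eq:orth}, the choice of $\Sigma$, and the estimate $\#B_i(\F_Q)\sim Q$,
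\[
Q^{-1}\sum_b\EE(X_{\kappa,b}X_{\kappa',b})\longrightarrow\delta_{\kappa\kappa'}\qquad(Q\to\infty).
\]
Expand a product of four or eight of the $X_\kappa$. Terms in which some $b$ occurs exactly once have mean $0$. The remaining terms in which some $b$ occurs three or more times contribute $o(1)$ in total. Only the pairings are left, so
\[
\EE(X_\kappa^8)\to105,\qquad \EE(X_\kappa^2X_{\kappa'}^2)\to1\quad(\kappa\ne\kappa').
\]
The integrands are nonnegative and $\#S(\F_Q)\sim\#\mathbb A(\F_Q)$. So the same numbers bound the upper limits of the averages over $S(\F_Q)$.

A lisse sheaf of weight $0$ on $S$ is geometrically semisimple, and the dimension of its geometric invariants is the upper limit of the absolute value of its average trace \cite{De}. Hence the geometric invariants of $\cH_\kappa^{\otimes8}$ have dimension at most $105$, which is their dimension for the full orthogonal group. By Guralnick and Tiep \cite[Theorem 1.4]{GT}, a reductive subgroup of $\mathrm O_N(\mathbb C)$, $N\ge5$, with this property contains $\mathrm{SO}_N$.

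For $\kappa\ne\kappa'$, the sheaf $\cH_\kappa^{\otimes2}\otimes\cH_{\kappa'}^{\otimes2}$ has only one line of geometric invariants. So the adjoint representations $\Lambda^2\cH_\kappa$ and $\Lambda^2\cH_{\kappa'}$ are not geometrically isomorphic. For odd $N$ we have $\mathrm O_N=\{\pm1\}\times\mathrm{SO}_N$, with $\mathrm{SO}_N$ simple. By Goursat's lemma, the Zariski closure of the monodromy group surjects onto the product of any two of the special orthogonal groups. It therefore contains the product of all of them (cf.\ \cite[\S1.8]{K1}).

So the monodromy group contains a compact Zariski dense subgroup of the semisimple $\Q_p$-group $\prod_{i,d}R_{K_d/\Q_p}\mathrm{SO}(H_{i,d})$. The Lie algebra of this subgroup is an ideal with nonzero projection to each simple factor. Hence the subgroup is open.
\end{proof}

\subsection{Lifting the symbols}
The function $\eta_i$ is a unit on $U_i$, so it has a Kummer class in $H^1(U_i,\Z/n)$. Pushing this forward by $\xi$ gives
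\[
\beta_i\in H^1(U_i,\cV/\cT).
\]
Fix $f\in S(k)$, and let $F$ be $l_i$ or one of its completions. Then $\Br(F)=0$, and $C_{\lambda_i}$ has an $F$-point. So the Hochschild--Serre sequence identifies the $p$-primary parts of $\Br((C_{\lambda_i})_F)$ and $H^1(F,J)$. Since $\operatorname{div}\omega$ is $n$ times a divisor of class $\xi$, the symbol $(\eta_i,\omega)$ corresponds, up to sign, to the image of $\beta_i$. We must therefore find $f$ for which each $\beta_i$ vanishes in $H^1(l_i,J)$.

\begin{lemma}\label{lem:lift}
The set $\Omega_i$ of vectors in $\bigoplus_dH_{i,d}$ whose image in $H^1(U_{i,f_0},\cV/\cT)$ is the restriction of $\beta_i$ is open and nonempty.
\end{lemma}

\begin{proof}
Write $U=U_{i,f_0}$, $\lambda=c_if_0$, and $\beta=\beta_i|_U$. The set is open because the kernel of $H^1(U,\cV)\to H^1(U,\cV/\cT)$ is a lattice.

In $\Br(l_i(t))$ we have
\[
\Bigl(\frac{t(t+1)}{t+\lambda},\ \frac{(t+1)(t+\lambda)}{(\lambda+1)t}\Bigr)=-(\lambda+1,\omega).
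\]
Indeed, both sides have residues $\lambda+1$, $(\lambda+1)^{-1}$, $\lambda+1$ at $t=0,1,\lambda$, and no other finite residues. Hence $(\lambda+1,\omega)=0$ in $\Br(l_i(C_\lambda))$.

Let $P\in B_i\setminus U$, and let $F_P$ be the completion of $l_i$ at $P$. If $P$ is not above $\Sigma$, then $\eta_i$ is a unit at $P$, and so an $n$th power in $F_P$. If $P$ is above $\Sigma$, then $\ord_P(\lambda+1)=\ord_P\lambda=\ord_P(c_ih^p)$ for some $h\in l^*$. By Proposition \ref{prop:form}(iii), $\eta_i$ is then a power of $\lambda+1$ times an $n$th power in $F_P$. In both cases $\beta$ vanishes in $H^1(F_P,J)$.

The identity component of the N\'eron model gives a $p$-divisible subgroup of finite index in $J(F_P)$. Thus $J(F_P)\otimes\Q_p/\Z_p=0$, and $\beta$ already vanishes in $H^1(F_P,\cV/\cT)$. It follows that $\beta$ comes from a class $\beta_c\in H^1_c(U,\cV/\cT)$.

The obstruction to lifting $\beta_c$ to $H^1_c(U,\cV)$ lies in $H^2_c(U,\cT)=\cT_{\pi_1(U)}(-1)$. Let $I$ be the inertia group at a simple pole of $\lambda$. It has no cohomology on $\cV$, so
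\[
H^0(I,\cV/\cT)\cong H^1(I,\cT)=\cT_I(-1).
\]
This group maps onto $H^2_c(U,\cT)$. We can therefore remove the obstruction by adding to $\beta_c$ the boundary of an element of $H^0(I,\cV/\cT)$, which does not change $\beta$. A lift of the modified class gives an element of $\Omega_i$.
\end{proof}

\subsection{Choice of $f$}
By Lemma \ref{lem:lift}, choose vectors $(h_{i,d})_d\in\Omega_i$ all of whose components are anisotropic. The space $h_{i,d}^\perp\subset H_{i,d}$ has even dimension, so a general element of its special orthogonal group has neither $1$ nor $-1$ as an eigenvalue. Open subgroups of this group are Zariski dense. By Lemma \ref{lem:open}, the monodromy group thus contains an element $\gamma\in\prod\mathrm{SO}(H_{i,d})$ that fixes every $h_{i,d}$ and has no eigenvalue $\pm1$ on any $h_{i,d}^\perp$.

Let $\gamma'\in\prod\mathrm O(H_{i,d})$ be sufficiently close to $\gamma$. On each $H_{i,d}$ it has determinant $1$. Since the dimension is odd, it has eigenvalue $1$. By continuity, this eigenvalue is simple, $-1$ is not an eigenvalue, and $\gamma'$ fixes a vector close to $h_{i,d}$. In particular, $\gamma'$ fixes a vector of each $\Omega_i$.

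By the Chebotarev theorem, some such $\gamma'$ is a Frobenius element at a closed point of $S$. Each $\beta_i$ defines a global section of the relative $H^1$ over $S$, so it is preserved by transport along paths. We obtain $f\in S(k)$, with field of definition $\F_Q\supset\F_q$, whose Frobenius $\Phi$ has the following properties:
\begin{enumerate}
\item[(a)] on each stalk $(\cH_{i,d})_f$, the eigenvalue $1$ of $\Phi^2$ is simple over $K_d$;
\item[(b)] for each $i$, some $\Phi$-invariant vector $h_i'\in\bigoplus_d(\cH_{i,d})_f$ maps to the restriction of $\beta_i$ in $H^1(U_{i,f},\cV/\cT)$.
\end{enumerate}
We show that this $f$ has the required property.

Fix $i$ and $d$. Let $F=\F_Q(B_i)$ and $E=\F_{Q^2}(B_i)$, and let $A/F$ be the fiber of $A_d$ at $\lambda_i$. The place $P_i$ has degree one, so it is inert in $E$. Inertia at $P_i$ acts nontrivially and unipotently on each $\cV_\chi$, so $A$ has purely toric reduction there. The pullbacks of the $\cV_\chi$ are semisimple and have a nontrivial unipotent local monodromy, so they are irreducible. Inertia at a simple pole distinguishes them for different pairs $\{\chi,\bar\chi\}$. Hence $\End_F(A)\otimes\Q=M_d$.

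The factors of $L(s,A_E)$ are $\det(1-Q^{2-2s}\Phi^2)$, taken on the components of $(\cH_{i,d})_f$. By (a), each has a simple zero at $s=1$. Theorem \ref{th:qiu} shows that $A(E)$ is infinite.

Consider the $K_d$-linear Kummer map
\[
A(E)\otimes\Q_p\longrightarrow H^1(U_{i,f},\cV_d).
\]
It is injective, because $A(E)$ is finitely generated and $H^0(U_{i,f},\cV_d)=0$. Its image is locally trivial at the boundary points, since $A(F_P)$ has a $p$-divisible subgroup of finite index. So the image lies in the $\Phi^2$-invariant part of $(\cH_{i,d})_f$. By (a), this part is a line over $K_d$, and the image is the whole line.

This holds for every $d$, so $h_i'$ is the Kummer class of an element of $J(l_i)\otimes\Q_p$. By (b), the image of $\beta_i$ in $H^1(l_i,J[p^\infty])$ comes from $J(l_i)\otimes\Q_p/\Z_p$. It therefore vanishes in $H^1(l_i,J)$, which means that $(\eta_i,\omega)=0$. This proves Proposition \ref{prop:split}, and with it Theorem \ref{th:main}. \qed

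\begin{thebibliography}{ABGV}

\bibitem[Al]{Al} A. A. Albert, \emph{Structure of algebras}, Amer. Math. Soc. Colloq. Publ. 24, revised printing, 1961.

\bibitem[ABGV]{ABGV} A. Auel, E. Brussel, S. Garibaldi, and U. Vishne, \emph{Open problems on central simple algebras}, Transform. Groups 16 (2011), 219--264.

\bibitem[BV]{BV} P. Belmans and M. Van den Bergh, \emph{Division algebras of degree 5 are cyclic}, arXiv:2612.05994.

\bibitem[CW]{CW} M. \c{C}iperiani and A. Wiles, \emph{Solvable points on genus one curves}, Duke Math. J. 142 (2008), 381--464.

\bibitem[dJ]{dJ} A. J. de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. 123 (2004), 71--94.

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem[GS]{GS} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Univ. Press, 2006.

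\bibitem[GT]{GT} R. M. Guralnick and P. H. Tiep, \emph{Decompositions of small tensor powers and Larsen's conjecture}, Represent. Theory 9 (2005), 138--208.

\bibitem[K1]{K1} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, 1990.

\bibitem[K2]{K2} N. M. Katz, \emph{Rigid local systems}, Ann. of Math. Stud. 139, 1996.

\bibitem[K3]{K3} N. M. Katz, \emph{Moments, monodromy, and perversity}, Ann. of Math. Stud. 159, 2005.

\bibitem[KRTY]{KRTY} B. \`E. Kunyavski\u\i, L. H. Rowen, S. V. Tikhonov, and V. I. Yanchevski\u\i, \emph{Division algebras that ramify only on a plane quartic curve}, arXiv:math/0410524.

\bibitem[Li]{Li} M. Lieblich, \emph{Twisted sheaves and the period-index problem}, Compos. Math. 144 (2008), 1--31.

\bibitem[Ma]{Ma} E. Matzri, \emph{Symbol length in the Brauer group of a field}, Trans. Amer. Math. Soc. 368 (2016), 413--427.

\bibitem[MR]{MR} B. Mazur and K. Rubin, \emph{Finding large Selmer rank via an arithmetic theory of local constants}, Ann. of Math. 166 (2007), 579--612.

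\bibitem[Qi]{Qi} C. Qiu, \emph{The Gross--Zagier--Zhang formula over function fields}, Math. Ann. 384 (2022), 625--731; arXiv:1903.02092.

\bibitem[RT]{RT} S. Rosset and J. Tate, \emph{A reciprocity law for $K_2$-traces}, Comment. Math. Helv. 58 (1983), 38--47.

\bibitem[RST]{RST} M. Rost, J.-P. Serre, and J.-P. Tignol, \emph{La forme trace d'une alg\`ebre simple centrale de degr\'e 4}, C. R. Math. Acad. Sci. Paris 342 (2006), 83--87.

\bibitem[Ro]{Ro} L. H. Rowen, \emph{Division algebras over $C_2$- and $C_3$-fields}, Proc. Amer. Math. Soc. 130 (2002), 1607--1610.

\bibitem[RS]{RS} L. H. Rowen and D. J. Saltman, \emph{Dihedral algebras are cyclic}, Proc. Amer. Math. Soc. 84 (1982), 162--164.

\bibitem[Ul]{Ul} D. Ulmer, \emph{$L$-functions with large analytic rank and abelian varieties with large algebraic rank over function fields}, Invent. Math. 167 (2007), 379--408.

\end{thebibliography}

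\end{document}
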